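\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage{tikz-cd}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{recoll}[thm]{Recollection}
\newtheorem{ques}[thm]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
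\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fj}{\mathfrak j}
\newcommand{\one}{\mathbf 1}
\newcommand{\Nuc}{\mathbf{Nuc}}
\newcommand{\Hilb}{\mathbf{Hilb}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Sh}{\mathbf{Sh}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\Rig}{\mathrm{Rig}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\Kan}{K^{\mathrm{an}}}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nat}{Nat}
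\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cro}{cr}

\title{The $K$-theory of nuclear modules on complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the continuous $K$-theory of the category $\Nuc$ obtained by rigidifying complex Hilbert spaces, and that of nuclear modules on any complex manifold. The answer is the fiber product of topological $K$-theory with Hodge-filtered de Rham cohomology, as predicted by Clausen's ``modified Hodge conjecture''. In particular, every Hodge class on a compact K\"ahler manifold comes rationally from the $K$-theory of nuclear modules.

As a first step, we show that the multiplication $\Nuc\otimes\Nuc\to\Nuc$ is a localization, so that the absolute Hochschild homology of nuclear modules agrees with its continuous counterpart.
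\end{abstract}

\tableofcontents

\setcounter{secnumdepth}{0}
\section{Introduction}
Localizing invariants work well over a rigid base, but the symmetric monoidal categories of analytic geometry are rarely rigid. Ramzi asks what should replace $K$-theory over a non-rigid base $\V$, and suggests that for locally rigid $\V$ the answer goes through the rigidification $\Rig(\V)$, see \cite[Question 4.61]{Ram} and the discussion following it. Efimov's work bears this out \cite{EfLim,EfRig}. For example, the rigidification of the $p$-complete derived category is a category of nuclear modules, and its $K$-theory is $\lim_nK(\ZZ/p^n)$.

This paper treats the archimedean place, where there is no tower like $\ZZ/p^n$ to compare with. Let $\V$ be the presentable stable category freely generated by the additive category of separable complex Hilbert spaces, and put
$$\Nuc:=\Rig(\V).$$
Concretely, $\Nuc$ is generated by sequential colimits of Hilbert spaces along operators with rapidly decreasing singular values. Spaces of holomorphic germs are of this kind, so a complex manifold $X$ has a structure sheaf with values in $\Nuc$. If $X$ is compact, the modules over it form a rigid category $\Nuc(X)$, and the \emph{analytic $K$-theory} of $X$ is $\Kan(X):=K(\Nuc(X))$. In general one takes a limit over compact subsets.

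Clausen has conjectured that the $K$-theory of nuclear modules on a complex manifold is the $K$-theoretic form of Deligne cohomology \cite{Cla}. Two things stand in the way of such a statement. The first is that $K$-theory only sees $\Nuc(X)$ as an abstract category. Its trace map lands in Hochschild homology over $\QQ$, which one expects to contain the enormous groups $\Omega^n_{\CC/\QQ}$. We show that rigidification removes all of these.

\begin{thmx}\label{thmA}
The multiplication $\Nuc\otimes_{\Sp}\Nuc\to\Nuc$ has a fully faithful right adjoint. For every dualizable $\Nuc$-module $\M$, the spectrum $\THH(\M)$ is $S^1$-equivariantly equivalent to the underlying spectrum of $\HH(\M/\Nuc)$. In particular, $\THH(\Nuc)\simeq\CC$.
\end{thmx}

The second is that one has to control the fiber of the trace map. Goodwillie's theorem says that this fiber does not see nilpotent thickenings. We prove that over $\Nuc$ it does not see the difference between a point and a germ of complex manifold either (Theorem \ref{thm:germ}). Applied on the Riemann sphere, this forces a form of Bott periodicity, and determines the $K$-theory of the base.

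\begin{thmx}\label{thmB}
The group $K_n(\Nuc)$ is $\ZZ$ for even $n\leq0$, it is $\CC/\ZZ$ for odd $n>0$, and it vanishes otherwise.
\end{thmx}

In classical terms, these are the relative algebraic $K$-groups of the ring of bounded operators on $\ell^2$ with respect to the intersection of all Schatten ideals. The main theorem is the corresponding statement for manifolds.

\begin{thmx}\label{thmC}
For every complex manifold $X$ there is a natural pullback square of spectra
\[\begin{tikzcd}
\Kan(X) \arrow[r]\arrow[d] & \prod_{p\in\ZZ}\RG(X,\Omega^{\geq p}_X)[2p]\arrow[d]\\
\RG(X,\KU)\arrow[r] & \prod_{p\in\ZZ}\RG(X,\CC)[2p]
\end{tikzcd}\]
in which the top map is the trace map and the bottom map is the Chern character.
\end{thmx}

For compact $X$, it follows that $\Kan_n(X)\otimes\QQ\cong\bigoplus_pH^{2p-n}_{\mathcal D}(X,\QQ(p))$. If $X$ is also K\"ahler, a class in $\KU^0(X)$ lifts to $\Kan_0(X)$ exactly when its Chern character consists of Hodge classes (Corollary \ref{cor:hodge}). So the Hodge conjecture holds once coherent sheaves are replaced by classes in the $K$-theory of nuclear modules. This includes the K\"ahler manifolds for which the version with coherent sheaves is false \cite{Voi}. We make no claim about algebraic cycles.

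\subsection{Prerequisites}
We use the theory of rigid categories from \cite[Section 4]{Ram}. From \cite{EfK} we use that localizing invariants extend uniquely to dualizable stable categories, compatibly with lax symmetric monoidal structures, and that the extensions of $K$ and $\THH$ preserve filtered colimits. The extension of $\THH$ is the trace of the identity functor. For the functoriality and circle action of traces, and their comparison with the cyclic bar construction, we refer to \cite{HSS}. The results on the $K$-theory of rings that we need are stated in Recollection \ref{rec:inf}. No condensed mathematics is required.

\subsection{Outline}
Section \ref{sec:prelim} describes $\Nuc$ in terms of operators. Section \ref{sec:diag} contains the proof of Theorem \ref{thmA}, and Section \ref{sec:germ} deals with the fiber of the trace map. Theorems \ref{thmB} and \ref{thmC} are deduced in Section \ref{sec:global}.

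\subsection{Relation to other work}
Nuclear modules in complex geometry were introduced by Clausen and Scholze \cite{CS}, and the shape of Theorem \ref{thmC} is Clausen's prediction. I do not know of a written formulation of his conjecture, and there are several candidates for the base category. What is proved here is the statement for the category $\Nuc$ above. We do not prove a comparison with liquid vector spaces, and we do not treat the variant with quasi-exponential decay suggested by the gaseous theory, see Question \ref{ques:gas}. The non-archimedean counterparts of Theorems \ref{thmA} and \ref{thmB} are due to C\'ordova Fedeli \cite{CF} and Efimov \cite{EfLim}.

The closest archimedean results concern operator ideals. Following Wodzicki \cite{Wod}, Corti\~nas and Thom \cite{CoT} show that after stabilizing by a Schatten ideal, algebraic and topological $K$-theory differ by algebraic cyclic homology over $\QQ$. Their method needs the ideal to contain an operator whose singular values decay only polynomially, which excludes our ideal, and it does not compute the cyclic homology term. Their homotopy invariance theorem, which goes back to Kasparov, Higson and Cuntz--Thom \cite{CuT}, is an input to Section \ref{sec:germ}. Fiber products as in Theorem \ref{thmC}, and regulators with values in $\CC^\times$, appear in \cite{Kar,CK}.

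Several ideas in the proofs are borrowed. The doubling argument in Section \ref{sec:add} adapts the computation of extensions of $\RR/\ZZ$ by $\RR$ in \cite[Lecture IV]{Cond}. Section \ref{sec:weighted} uses the dual of the fact that separable commutative algebras have discrete mapping spaces, cf.\ \cite{Sep}. The use of infinite products to control an inverse limit in $K$-theory follows the example of \cite{EfLim}.

\subsection{Conventions and notations}
\begin{itemize}
\item Categories are $\infty$-categories unless we call them $1$-categories. An unadorned tensor product of presentable stable categories is taken over $\Sp$, and $f^R$ is the right adjoint of $f$.
\item We write $\Gamma=\map(\one,-):\Nuc\to\Sp$, and $\RG(Z,-)$ for sheaf cohomology. In $\Omega^{\geq p}$, the sheaf $\Omega^i$ of holomorphic forms sits in cohomological degree $i$.
\item $K$ is nonconnective $K$-theory, $\HC^-=\THH^{hS^1}$ and $\HP=\THH^{tS^1}$. We apply them only to $\QQ$-linear categories, for which $\THH$ is Hochschild homology over $\QQ$. The trace map $K\to\HC^-$ is lax symmetric monoidal \cite{BGT}, and $\Kinf$ is its fiber.
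\item Manifolds are second countable, so equivalences of sheaves of spectra on them are detected on stalks. A polydisc is centered at $0\in\CC^d$ and has equal radii.
\end{itemize}

\setcounter{secnumdepth}{3}
\section{Preliminaries: nuclear spaces}\label{sec:prelim}
We begin with a definition of $\Nuc$ that is suited to computations, and then check that it agrees with the one in the introduction.

\begin{nota}
Let $\Hilb$ be the $1$-category of separable complex Hilbert spaces and bounded operators, with the Hilbert tensor product. Let $\V$ be the category of additive presheaves of spectra on $\Hilb$, with Day convolution. It is the category of right modules over $B:=\mathrm{End}(\ell^2)$, and it contains the $1$-category $\Ind(\Hilb)$ as a full symmetric monoidal subcategory closed under filtered colimits.

For $p>0$, let $\LL^p$ be the Schatten ideal, with quasi-norm $\|T\|_p=(\sum_ns_n(T)^p)^{1/p}$. Recall that $\|T\|_p$ decreases with $p$, that $\|-\|_p^p$ is subadditive for $p\leq1$, and that $\|ST\|_r\leq\|S\|_p\|T\|_q$ if $1/r=1/p+1/q$. We put $J:=\bigcap_{p>0}\LL^p$ and call its elements \emph{rapid} operators. A tensor product of rapid operators is rapid. By polar decomposition, each rapid operator is a composite of two rapid operators.
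\end{nota}

\begin{defn}
An ind-object $\colim_iH_i$ of $\Hilb$ is \emph{nuclear} if for every $i$ some transition map $H_i\to H_j$ is rapid. We let $\Nuc\subset\V$ be the localizing subcategory generated by the nuclear ind-objects. It contains $\one=\CC$ and is closed under tensor products.
\end{defn}

\begin{cons}\label{cons:nu}
For $H\in\Hilb$, let $\nu H$ be the presheaf $J(-,H)$. It is the filtered union of the representable subpresheaves given by injective rapid operators $H'\to H$, and taking square roots shows that it is nuclear. Extend $\nu$ to a colimit-preserving functor $\V\to\Nuc$, with a transformation $\nu\to\id_\V$. For a nuclear ind-object we have $\colim_iJ(-,H_i)=\colim_i\Hom(-,H_i)$, so this transformation is invertible on $\Nuc$. The two maps $\nu\nu H\to\nu H$ coincide, because $\nu H\to H$ is injective. Hence $\nu$ is right adjoint to the inclusion $\Nuc\subset\V$.
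\end{cons}

\begin{prop}
$\Nuc$ is rigid, and it is the rigidification of $\V$.
\end{prop}
\begin{proof}
The unit is compact. A nuclear ind-object is a filtered colimit of sequential ones \cite[Section 2.2]{Aok}, and a sequential one $\colim_nH_n$ is also $\colim_n\nu H_n$. By \cite[Corollary 4.60]{Ram}, rigidity follows if $\nu T$ is trace-class in $\Nuc$ for every rapid $T:H\to H'$. Factor $T$ into rapid operators $H\to D\to H'$. They are Hilbert--Schmidt, so they define maps $D^*\otimes H\to\one$ and $\one\to H'\otimes D^*$. The second lifts to $\nu H'\otimes\nu D^*$, since $D\to H'$ is a composite of three rapid operators. These maps exhibit $\nu T$ as trace-class.

The second claim is not used later. By \cite[Corollary 4.75 and Theorem 4.81]{Ram}, $\Rig(\V)$ is a full subcategory of $\V$ containing $\Nuc$, generated by colimits $Y$ of $\QQ_{\geq0}$-diagrams with trace-class transition maps. We must show that $Y\otimes_BB/J=\cofib(\nu Y\to Y)$ vanishes. Trace-class maps factor through compact objects. So $Y$ is a sequential colimit of compact objects along maps $f$ each of which is, for every $n$, a composite of $n$ trace-class maps between compact objects. Compact objects are bounded complexes of Hilbert spaces, and a trace-class map between them is represented by a chain map whose components are sums of products of two Hilbert--Schmidt operators. Thus $f\otimes_BB/\LL^{1/n}$ is null for all $n$.

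Now $B/J=\lim_nB/\LL^{1/n}$. Indeed, given $x_n\in\LL^{1/n}$, we can subtract operators of finite rank to arrange $\|x_n\|_{1/n}\leq2^{-n}$, and then $\sum_{n\geq m}x_n$ converges in $\LL^{1/m}$ for all $m$. So $f\otimes_BB/J$ lies in the $\lim^1$ term of a Milnor sequence. A map that is null at every stage of the tower acts by zero on that term. Hence the composite of two consecutive maps $f\otimes_BB/J$ is null.
\end{proof}

\begin{lm}\label{lm:ideal}
Let $A=\colim_iA_i$ be a nuclear ind-object with a commutative algebra structure, and put
$$B_A:=\colim_i\Hom(\ell^2,A_i\otimes\ell^2),\qquad J_A:=\colim_iJ(\ell^2,A_i\otimes\ell^2).$$
Then $J_A$ is an ideal in the ring $B_A$, and for every localizing invariant $E$ there is a fiber sequence $E(\Mod_A(\Nuc))\to E(B_A)\to E(B_A/J_A)$, natural in $A$.
\end{lm}
\begin{proof}
The category $\Mod_A(\V)$ has the compact generator $A\otimes\ell^2$, with endomorphism ring $B_A$. The inclusion of $\Mod_A(\Nuc)$ has a colimit-preserving right adjoint, given by $\nu$ on underlying objects. So the image of $A\otimes\ell^2$ is a compact generator of the quotient, with endomorphisms $\map_\V(\ell^2,\cofib(\nu(A\otimes\ell^2)\to A\otimes\ell^2))=B_A/J_A$.
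\end{proof}

\begin{ex}\label{ex:germs}
Let $Z$ be a compact subset of a complex manifold. Fix a volume form, and let $A^2(U)$ be the Hilbert space of square-integrable holomorphic functions on $U$. Put $\OO(Z):=\colim_UA^2(U)$, over the relatively compact open neighborhoods of $Z$. If $U'$ is relatively compact in $U$, restriction is rapid: cover $U'$ by finitely many coordinate polydiscs and truncate Taylor series. So $\OO(Z)$ is nuclear. We have $\OO(Z)\otimes\OO(Z')=\OO(Z\times Z')$, and restriction to the diagonal makes $\OO(Z)$ a commutative algebra. The ring $B_{\OO(Z)}$ consists of the germs along $Z$ of holomorphic $B$-valued functions.
\end{ex}

\section{The diagonal}\label{sec:diag}
This section is devoted to Theorem \ref{thmA}. The obstruction to it is an automorphism of a symmetric monoidal functor $R\otimes-$ on $\Nuc$, which we have to trivialize coherently. We first do so on the nuclear spaces $P(X)$ freely generated by sets. We then show that a nuclear space $V$ is, naturally in $V$, a retract of the additive approximation to $P(V)$.

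\subsection{Weighted sets}\label{sec:weighted}
\begin{defn}
A \emph{weighted set} is a set $X$ with a collection of functions $w:X\to[0,\infty)$, called weights, such that $\sum_xw(x)^p<\infty$ for all weights $w$ and all $p>0$. We require that finitely supported functions be weights, and that weights be closed under sums, square roots and passage to smaller functions. A morphism is a map $f$ such that the sum $f_*w$ along the fibers is a weight whenever $w$ is.
\end{defn}

Subsets of weighted sets are weighted sets. Finite products exist, and the weights on $X\times Y$ are the functions bounded by some $w\otimes w'$. This follows from the inequality $(f,g)_*w\leq(f_*w)^{1/2}\otimes(g_*w)^{1/2}$.

\begin{cons}
For a weighted set $X$ and $H\in\Hilb$, let $P(X)(H)$ be the space of families $(\xi_x)_{x\in X}$ in $H^*$ such that $x\mapsto\|\xi_x\|$ is a weight. This is functorial in $X$ by summing along fibers. For a weight $w$, let $\ell^2_w$ be the Hilbert space of functions $a$ on the support of $w$ with $\sum|a(x)/w(x)|^2<\infty$. Since weights have square roots, $P(X)=\colim_w\ell^2_w$, and this ind-object is nuclear. In particular $P(X\times Y)=P(X)\otimes P(Y)$.

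So $P$ is a symmetric monoidal functor to $\Nuc$, and it lifts to cocommutative coalgebras. A partition of $X$ into two subsets decomposes the coalgebra $P(X)$ as a direct sum. A function $\varphi:X\to\CC$ such that $\varphi w$ is summable for all weights $w$ defines a map $P(X)\to\one$, and convolution of such maps is the pointwise product.
\end{cons}

\begin{prop}\label{prop:coalg}
Let $R$ be a commutative algebra in $\Nuc$, and let $\sigma$ be an automorphism of the symmetric monoidal functor $R\otimes-:\Nuc\to\Mod_R(\Nuc)$. The induced automorphism of the functor $X\mapsto R\otimes P(X)$ is homotopic to the identity.
\end{prop}
\begin{proof}
We work with cocommutative coalgebras in $\Mod_R(\Nuc)$. Their finite products are tensor products, and their colimits are computed on underlying objects. For a coalgebra $C$, the group $\pi_0\map_R(C,R)$ is a commutative ring. We use the following fact.
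\begin{itemize}
\item[$(*)$] An inclusion $C\to C\oplus C'$ is a monomorphism of coalgebras, and a map to $C\oplus C'$ factors through it exactly when the idempotent corresponding to $C'$ pulls back to zero.
\end{itemize}
To see this, pass to the opposite of a small stable symmetric monoidal subcategory containing the objects involved, and then to its ind-completion. There $(*)$ says that a projection of commutative algebras $A\times A'\to A$ is the localization at an idempotent.

Let $C=R\otimes P(X)$. The diagonal $X\to X\times X$ is an isomorphism onto a weighted subset, so the diagonal $C\to C\otimes C$ is an inclusion as in $(*)$. Thus $C$ is a $0$-truncated coalgebra, and $X\mapsto R\otimes P(X)$ takes values in a $1$-category. It is therefore enough to show that $\sigma$ is the identity on each coalgebra $C$ separately.

For a weight $w$, let $X_w$ be the support of $w$, whose weights are the functions bounded by a multiple of some $w^{1/k}$. Then $P(X)=\colim_wP(X_w)$. As mapping spaces into $C$ are sets, we may assume that $X=X_w$. Enumerate $X$ as $x_1,x_2,\dots$ so that $w(x_n)$ is non-increasing, and put $\varphi(x_n)=n$. Since $w(x_n)$ decreases faster than any power of $n$, this defines a map $\varphi:P(X)\to\one$. As $\sigma$ is natural and is the identity on the unit, $\varphi\sigma=\varphi$ in $\pi_0\map_R(C,R)$.

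Let $\chi$ be the indicator function of the complement of the diagonal in $X\times X$. We have $\chi(x,y)=(\varphi(x)-\varphi(y))g(x,y)$ for a bounded function $g$. So the pullback of $\chi$ along the coalgebra map $(\sigma,\id):C\to C\otimes C$ is a multiple of $\varphi\sigma-\varphi=0$. By $(*)$, this map factors through the diagonal, which means that $\sigma\simeq\id$.
\end{proof}

\subsection{Additive approximation}\label{sec:add}
We call a functor \emph{additive} if it preserves finite direct sums. The next lemma is a variant of a standard construction, cf.\ \cite{JM}.

\begin{lm}\label{lm:D}
Let $\A$ be a small additive $1$-category and $\mathcal C$ a presentable stable category. The inclusion of additive functors into $\Fun(\A,\mathcal C)$ has a left adjoint $D$. It commutes with restriction along additive functors $\A'\to\A$ and with colimit-preserving functors $\mathcal C\to\mathcal C'$.
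\end{lm}
\begin{proof}
Put $\bar F=\cofib(F(0)\to F)$, and let $\cro F(X,Y)$ be the complement of the summand $\bar F(X)\oplus\bar F(Y)$ of $\bar F(X\oplus Y)$. Let $TF(X)$ be the cofiber of the map $\cro F(X,X)\to\bar F(X)$ induced by addition, and put $DF=\colim_nT^nF$. This formula has the stated compatibilities.

The inclusion $\cro F(X,Y)\to\bar F(X\oplus Y)$ factors through $\cro F(X\oplus Y,X\oplus Y)$. So $\cro F(X,Y)\to\cro TF(X,Y)$ is null, and $DF$ is additive. Now let $G$ be additive. Since $\oplus$ is adjoint to the diagonal of $\A$ on both sides, transformations $\cro F(X,X)\to G(X)$ are the same as transformations $\cro F(X,Y)\to G(X)\oplus G(Y)$. The spectrum of these is zero, because $\cro F(X,0)=\cro F(0,Y)=0$. Likewise there are no nonzero transformations from a constant functor to $G$. So $F\to DF$ induces an equivalence on maps to $G$.
\end{proof}

A bornological set is a weighted set: its weights are the functions with bounded support that are $p$-summable for all $p$. This respects finite products. We give real Hilbert spaces their norm-bounded subsets, lattices $\ZZ^r$ their finite subsets, and the tori $(\RR/\ZZ)^r$ and the set $\NN$ all their subsets. Thus $P$ and $DP$ are defined on any small additive category of bornological abelian groups, and by Lemma \ref{lm:D} the values of $DP$ do not depend on the choice of that category.

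For a separable real Hilbert space $V$ with complexification $V_\CC$, there is a natural map
$$\epsilon:P(V)\to\nu V_\CC,\qquad(\xi_v)_{v\in V}\mapsto\sum_vv\otimes\xi_v.$$
The sum is rapid because $\|-\|_p^p$ is subadditive for $p\leq 1$. The target is additive in $V$, so $\epsilon$ factors through $DP$.

\begin{prop}\label{prop:linear}
The functor $V\mapsto\cofib(DP(V)\to\nu V_\CC)$ sends rapid operators to null maps.
\end{prop}

The proof consists of two telescoping sums, which we first have to make sense of. Let $(\A,F)$ be one of the following:
\begin{enumerate}
\item[(a)] $\A$ is the category of tori and $F=P$;
\item[(b)] $\A$ is the category of separable real Hilbert spaces and $F=\cofib(\epsilon)$.
\end{enumerate}
A sequence $U=(U_k:V\to V')_{k\geq0}$ in $\A$ is \emph{bounded} if $\NN\times V\to V'$ is a map of bornological sets. This is automatic in case (a), and means $\sup\|U_k\|<\infty$ in case (b).

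\begin{lm}\label{lm:sum}
To each bounded sequence $U$ and each $a\in\bigcap_{p>0}\ell^p(\NN)$ one can attach a homotopy class of maps $\langle a,U\rangle:DF(V)\to DF(V')$, with the following properties.
\begin{enumerate}
\item It is additive in $a$ and in $U$, and it only depends on the $U_k$ with $a_k\neq0$.
\item If $a_0=1$, then $\langle a,U\rangle=DF(U_0)+\langle a^+,U^+\rangle$, where $a^+_k=a_{k+1}$ and $U_k^+=U_{k+1}$.
\item It vanishes if $U$ is the termwise composite of bounded sequences $V\to V''\to V'$ with $DF(V'')=0$.
\end{enumerate}
\end{lm}
\begin{proof}
Let $\A_b$ be the additive category with the objects of $\A$ and bounded sequences as morphisms. We extend $P(\NN)\otimes F$ from the constant sequences to a functor $\tilde F$ on $\A_b$. On $P(\NN)\otimes P(V)=P(\NN\times V)$, a sequence acts through $(k,v)\mapsto(k,U_kv)$.

In case (b), the formula $e_k\otimes v\mapsto U_kv$ defines a map $P(\NN)\otimes\nu V_\CC\to\nu V'_\CC$. Indeed, for a weight $w$ and a rapid $S:H\to V_\CC$, the resulting operator on $\ell^2_w\otimes H\cong\ell^2\otimes H$ is the rapid operator $\mathrm{diag}(w^{1/2})\otimes S$ followed by the bounded row $(w_k^{1/2}U_k)_k$. Using the comultiplication of $P(\NN)$, we get an action $e_k\otimes v\mapsto e_k\otimes U_kv$ on $P(\NN)\otimes\nu V_\CC$. It is functorial and compatible with $\epsilon$. This can be checked on underlying vector spaces, since all the ind-objects involved have injective transition maps. We let $\tilde F$ be the cofiber.

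By Lemma \ref{lm:D}, $D\tilde F$ is an additive functor on $\A_b$ extending $P(\NN)\otimes DF$. Regard $a$ as a map $\one\to P(\NN)$, and define $\langle a,U\rangle$ as
$$DF(V)\xrightarrow{a}P(\NN)\otimes DF(V)\xrightarrow{D\tilde F(U)}P(\NN)\otimes DF(V')\xrightarrow{\text{counit}}DF(V').$$
Biadditivity and (3) are clear, and for a constant sequence we get $(\sum a_k)DF(U_0)$. A map $s:\NN\to\NN$ gives an additive reindexing functor $s^*:\A_b\to\A_b$, and $P(s)\otimes\id$ is a natural transformation $\tilde Fs^*\to\tilde F$. Applying $D$ gives $\langle s_*a,U\rangle=\langle a,s^*U\rangle$. Taking for $s$ a retraction onto the support of $a$ proves the rest of (1). Taking the constant map $0$ and the successor map proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
\emph{Step 1: $DP(\RR/\ZZ)=0$.} In case (a), let $a_k=2^{-k}$ and let $U_k$ be multiplication by $2^k$. Then $\langle a^+,U^+\rangle=\langle a/2,2U\rangle=\langle a,U\rangle$. By (2), the identity of $DP(\RR/\ZZ)$ is null.

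\emph{Step 2: $DP(\RR)\to\CC$ is an equivalence.} The \v Cech nerve $G_\bullet$ of $\RR\to\RR/\ZZ$ is the simplicial bornological group $\RR\times\ZZ^\bullet$ associated with the complex $\ZZ\to\RR$. For each lattice $\Lambda$, the map $\Lambda\otimes\RR\to\Lambda\otimes\RR/\ZZ$ has a section in bornological sets, so $\colim P(\Lambda\otimes G_\bullet)\simeq P(\Lambda\otimes\RR/\ZZ)$. Apply $D$ in the variable $\Lambda$ and evaluate at $\ZZ$. Since $DP$ is additive, we obtain $\cofib(DP(\ZZ)\to DP(\RR))\simeq DP(\RR/\ZZ)=0$.

On lattices, $P(\Lambda)=\one\otimes\Sigma^\infty_+\Lambda$. Additive functors from lattices to spectra are $\ZZ$-modules, via evaluation at $\ZZ$. By the Yoneda lemma, the additive approximation of $\Sigma^\infty_+\Lambda$ is therefore the Eilenberg--MacLane spectrum of $\Lambda$. As $\Nuc$ is $\QQ$-linear, $DP(\ZZ)\simeq\one$. The map $DP(\ZZ)\to\CC$ is nonzero, since $P(\ZZ)\to\CC$ is, and so it is an equivalence.

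\emph{Step 3.} We are now in case (b), where $DF$ is the functor in the statement, and $DF(\RR)=0$. Every rapid operator factors through a rapid operator $T=\mathrm{diag}(2^{-m_n})_{n\geq0}$ on real $\ell^2$, with integers $0\leq m_0\leq m_1\leq\cdots$. So we need only treat $T$. Let $T_n$ be $T$ with its first $n$ entries replaced by zero, and put $m_{-1}=0$. List the pairs $(n,j)$ with $n\geq0$ and $m_{n-1}\leq j\leq m_n$ in lexicographic order. If $(n,j)$ is the $k$-th pair, put
$$a_k=2^{-j},\qquad U_k=2^jT_n.$$
Then $\|U_k\|\leq1$, $a_0=1$, $U_0=T$, and $\sum_ka_k^p\leq\sum_j2^{-jp}+\sum_n2^{-m_np}<\infty$.

There are two kinds of indices $k$. If $j<m_n$, then $a_{k+1}=a_k/2$ and $U_{k+1}=2U_k$. If $j=m_n$, then $a_{k+1}=a_k$ and $U_k-U_{k+1}$ is the projection $\pi_n$ onto the $n$-th coordinate axis. Write $a=a'+a''$ according to the two kinds. By (1) and (2),
$$DF(T)=\langle a,U\rangle-\langle a^+,U^+\rangle=\langle a',U\rangle-\langle a'/2,2U\rangle+\langle a'',(\pi_{n(k)})_k\rangle.$$
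The first two terms cancel. The last vanishes by (3), as $(\pi_{n(k)})_k$ factors through $\RR$.
\end{proof}

For a complex Hilbert space $V$ we have $V_\CC=V\oplus\bar V$. Let $\epsilon':P(V)\to\nu V$ be the first component of $\epsilon$.

\begin{cor}\label{cor:detect}
Let $G:\Nuc\to\Nuc$ preserve colimits. Two natural transformations $\id\to G$ are homotopic if the induced transformations $P\xrightarrow{\epsilon'}\nu\to G\nu$ of functors on $\Hilb$ are homotopic.
\end{cor}
\begin{proof}
As $G\nu$ is additive, the two transformations $DP\to\nu\to G\nu$ are homotopic. Additive functors $\Hilb\to\Nuc$ are the same as colimit-preserving functors $\V\to\Nuc$, so we may extend to $\V$ and then restrict to $\Nuc$. By Proposition \ref{prop:linear}, the extension of $\cofib(DP(V)\to\nu V\oplus\nu\bar V)$ vanishes on nuclear ind-objects, hence on $\Nuc$. So on $\Nuc$, the transformation $DP\to\nu\simeq\id$ has a section.
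\end{proof}

\subsection{Hochschild homology}
\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\W=\Nuc\otimes\Nuc$, with inclusions $i_1,i_2:\Nuc\to\W$ and multiplication $\mu$. Consider the commutative algebras $\Delta=\mu^R(\one)$ and $R=\mu(\Delta)$. By rigidity, $\mu^R$ is $\W$-linear and preserves colimits. So $\mu\mu^R\simeq R\otimes-$, and we have to show that the counit $R\to\one$ is an equivalence. It is a retraction of the unit of $R$, so it suffices to show that $R\to\one\to R$ is homotopic to the identity in $\Nuc$.

The functor $\mu^R$ is conservative, and the Barr--Beck theorem identifies $\mu$ with the symmetric monoidal functor $\Delta\otimes-:\W\to\Mod_\Delta(\W)$. From $\mu i_2\simeq\id\simeq\mu i_1$ we get a symmetric monoidal equivalence $\Delta\otimes i_2(-)\simeq\Delta\otimes i_1(-)$. Applying $\mu$ to it gives an automorphism $\sigma$ of the symmetric monoidal functor $R\otimes-:\Nuc\to\Mod_R(\Nuc)$. Let $e:\id\to R\otimes-$ be the unit.

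By the self-duality of $\Nuc$ \cite[Corollary 4.58]{Ram}, the formula $\Phi(N)(Y)=i_2^R(N\otimes i_1Y)$ defines an equivalence $\Phi:\W\simeq\Fun^L(\Nuc,\Nuc)$. It sends $\mu^RM$ to $M\otimes-$. Thus, naturally in $M\in\Nuc$,
$$\Map(R,M)\simeq\Map(\Delta,\mu^RM)\simeq\Nat(\id,M\otimes-).$$
The counit $R\to\one$ corresponds to the identity, so $R\to\one\to R$ corresponds to $e$. The identity of $R$ corresponds to $\sigma e$. Indeed, the equivalence $Y\simeq\Phi(\Delta)(Y)$ is adjoint to the map $c:i_2Y\to\Delta\otimes i_2Y\simeq\Delta\otimes i_1Y$, and its composite with $\Phi(\Delta\to\mu^R\mu\Delta)$ is $\mu(c)=(\sigma e)_Y$.

By Proposition \ref{prop:coalg}, $e$ and $\sigma e$ are homotopic as transformations $P\to R\otimes P$. By naturality, they induce homotopic transformations $P\to\nu\to R\otimes\nu$ on $\Hilb$. Corollary \ref{cor:detect} gives $\sigma e\simeq e$. This proves that $\mu^R$ is fully faithful.

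Now let $\M$ be a dualizable $\Nuc$-module. The action $\alpha:\Nuc\otimes\M\to\M$ is $\mu\otimes_{\Nuc}\M$, so its right adjoint is $\Nuc$-linear, colimit-preserving and fully faithful. It induces an $S^1$-equivariant map of $\Nuc$-linear traces
$$\one\otimes\THH(\M)=\tr(\id_{\Nuc\otimes\M})\to\tr(\alpha^R\alpha)\simeq\tr(\alpha\alpha^R)\to\tr(\id_\M)=\HH(\M/\Nuc),$$
in which the last arrow is an equivalence. It remains to see that $\THH(\M)\to\Gamma\tr(\alpha^R\alpha)$ is an equivalence. We show more generally that
$$\tr_{\Sp}(G)\to\Gamma\tr(\alpha^R\alpha\circ(\id\otimes G))$$
is one for every $G\in\Fun^L(\M,\M)$. Both sides preserve colimits in $G$, so we may assume $G=g(-)\otimes m$ with $m\in\M$ and $g\in\Fun^L(\M,\Sp)$. Let $j=\one\boxtimes-:\M\to\Nuc\otimes\M$, so that $j^R=\Gamma\otimes\id$. The map is then $g$ applied to the unit $m\to j^R\alpha^R\alpha jm$, which is invertible because $\alpha j\simeq\id$.
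\end{proof}

For $Z$ as in Example \ref{ex:germs}, Theorem \ref{thmA} identifies $\THH(\Mod_{\OO(Z)}(\Nuc))$ with the realization of the cyclic vector space whose $n$-th term consists of the holomorphic germs along $Z^{n+1}$. Differentiating in the last $n$ variables, restricting to the diagonal and dividing by $n!$ gives the usual Hochschild--Kostant--Rosenberg map of mixed complexes
\begin{equation}\label{eq:hkr}
\THH(\Mod_{\OO(Z)}(\Nuc))\to\Big(\bigoplus_n\Omega^n(Z)[n],\ d\Big).
\end{equation}
Here $\Omega^n(Z)$ is the space of germs of holomorphic forms, and $d$ gives the circle action.

\begin{cor}\label{cor:hkr}
If $Z\subset\CC^d$ is a closed polydisc, possibly of radius $0$, then \eqref{eq:hkr} is an equivalence.
\end{cor}
\begin{proof}
For $d=1$, the sequence $\OO(Z\times Z)\xrightarrow{z-z'}\OO(Z\times Z)\to\OO(Z)$ is split exact in $\Ind(\Hilb)$, by divided differences. Taking tensor powers, we see that $\OO(Z)$ is an idempotent algebra over $\CC[z]=\CC[z_1,\dots,z_d]$ in $\Nuc$. Hence $\HH(\OO(Z)/\Nuc)\simeq\OO(Z)\otimes_{\CC[z]}\HH(\CC[z]/\CC)$. The map \eqref{eq:hkr} is linear over the ring of germs, so the claim follows from the case of polynomials.
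\end{proof}

\section{Infinitesimal $K$-theory of germs}\label{sec:germ}
We now turn to the fiber of the trace map. Our aim is the following theorem.

\begin{thm}\label{thm:germ}
Let $\OO_0=\OO(\{0\})$ be the algebra of holomorphic germs at $0\in\CC^d$. The map $\Kinf(\Nuc)\to\Kinf(\Mod_{\OO_0}(\Nuc))$ is an equivalence.
\end{thm}

With a Schatten ideal in place of $J$, this would follow from known homotopy invariance results. The Schatten ideals differ from each other by nilpotent extensions, but $J$ is only their intersection. We bridge this gap by an Eilenberg swindle.

\begin{recoll}\label{rec:inf}
For a non-unital $\QQ$-algebra $I$, put $F(I)=\fib(\Kinf(\QQ\oplus I)\to\Kinf(\QQ))$ and $F_n=\pi_nF$.
\begin{enumerate}
\item $F$ sends short exact sequences of non-unital $\QQ$-algebras to fiber sequences \cite{Cor}.
\item $F$ vanishes on nilpotent algebras, and $K_n(S,I)\cong\HC_{n-1}(S,I)$ naturally for a nilpotent ideal $I$ in a $\QQ$-algebra $S$ \cite{Goo}.
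\item $F$ is matrix stable. Consequently, if $I$ is an ideal in $S$ and $v'v=1$ in $S$, then $x\mapsto vxv'$ induces the identity of $F_n(I)$ \cite[Section 2.2]{Match}.
\item Let $\hot$ be the completed projective tensor product. The functor $L\mapsto F_n(L\hot\LL^2)$ on non-unital complex Banach algebras sends smoothly homotopic homomorphisms to equal maps. This is the diffeotopy invariance theorem for split exact, matrix stable functors, see \cite{CuT} and \cite[Theorems 6.1.6 and 6.2.1]{CoT}.
\item Nonconnective $K$-theory preserves products of additive $1$-categories \cite{Car,KW}.
\end{enumerate}
\end{recoll}

\begin{lm}\label{lm:prod}
Let $S_k$ be unital $\QQ$-algebras with $S_k\cong S_k^{\oplus2}$ as right modules, and let $I_k\subset S_k$ be ideals. Then $F(\prod_kI_k)\simeq\prod_kF(I_k)$.
\end{lm}
\begin{proof}
The rings $S_k/I_k$ satisfy the same hypothesis, so by (1) we may assume $I_k=S_k$. Each finitely generated projective $S_k$-module is a summand of $S_k$. Hence the category of such modules over $\prod S_k$ is the product of those over the $S_k$, and $K(\prod S_k)\simeq\prod K(S_k)$ by (5). The same applies to the dual numbers $S_k[\varepsilon]$. By (2), $K_{n+1}(S[\varepsilon])$ has $\HH_n(S/\QQ)$ as a natural retract, namely the part of weight $1$ in $\HC_n(S[\varepsilon],\varepsilon)$. So $\THH$ preserves our product, and therefore so do $\HC^-$ and $\Kinf$.
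\end{proof}

\begin{cons}
Let $D$ be a closed polydisc of positive radius, and let $S$ be the uniform closure of the $B$-valued polynomials on $D$. For a continuous $x:D\to\LL^p$, put $\|x\|_p=\sup_z\|x(z)\|_p$. Let $\fa_p=\fa_p(D)$ be the closure under $\|-\|_p$ of the polynomials with coefficients of finite rank and no constant term. These are ideals of $S$, increasing with $p$, and $\fa_p^2\subset\fa_{p/2}$. Put $\fa_0=\bigcap_{p>0}\fa_p$. It is dense in each $\fa_p$.
\end{cons}

\begin{prop}\label{prop:inj}
The map $F_n(\fa_0)\to F_n(\fa_2)$ is injective for all $n$.
\end{prop}
\begin{proof}
For $k\geq0$ put $p_k=2^{1-k}$ and $I_k=\fa_{p_k}$. Consider the algebra
$$\Pi=\Big\{(x_k)\in\prod_kI_k\ :\ \sum_{k\geq m}\|x_k\|_{p_m}^{p_m}<\infty\text{ for all }m\Big\}.$$
By density, each class in $I_k/\fa_0$ has a representative with $\|x_k\|_{p_k}\leq2^{-k}$, and a sequence of such representatives lies in $\Pi$. So we have a short exact sequence
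$$0\to\Pi_0\to\Pi\to\prod_kI_k/\fa_0\to0.$$
The shift $\tau(x)_k=x_{k+1}$ acts on it, and $\mathrm{pr}_0$ maps it to $0\to\fa_0\to I_0\to I_0/\fa_0\to0$.

A sequence in $\Pi_0$ has $x_k\in\fa_0$ and $\sum_k\|x_k\|_p^p<\infty$ for all $p$. Choosing a unitary $\ell^2\cong\bigoplus_k\ell^2$, we therefore get a block sum homomorphism $\Sigma:\Pi_0\to\fa_0$. There are isometries $v_0,v_1\in B$ with orthogonal images such that $\Sigma(x)=v_0x_0v_0^*+v_1\Sigma(\tau x)v_1^*$. Since $F$ preserves finite products, (3) gives
\begin{equation}\label{eq:swindle}
\Sigma_*=(\mathrm{pr}_0)_*+\Sigma_*\tau_*:F_n(\Pi_0)\to F_n(\fa_0).
\end{equation}

Let $\xi\in F_n(\fa_0)$ map to zero in $F_n(I_0)$, so that $\xi=\partial y_0$ with $y_0\in F_{n+1}(I_0/\fa_0)$. The algebras $I_k/I_{k+1}$ have square zero. So $y_0$ lifts to a compatible family $y_k\in F_{n+1}(I_k/\fa_0)$. Lemma \ref{lm:prod} applies to these ideals of $S/\fa_0$, since $B\subset S$. It shows that the $y_k$ come from a unique class $y\in F_{n+1}(\prod_kI_k/\fa_0)$, and uniqueness gives $\tau_*y=y$. Then $\partial y\in F_n(\Pi_0)$ is fixed by $\tau_*$, and $(\mathrm{pr}_0)_*\partial y=\xi$. By \eqref{eq:swindle}, $\xi=0$.
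\end{proof}

Let $\fj(D)$ be the kernel of the map $J_{\OO(D)}\to J$ given by evaluation at $0$. We compare it with $\fa_0(D)$, viewing both as algebras of $B$-valued functions.

\begin{lm}\label{lm:sandwich}
If $D'$ is a strictly smaller polydisc than $D$, restriction defines homomorphisms $\fj(D)\to\fa_0(D)\to\fj(D')$.
\end{lm}
\begin{proof}
We may assume that $D$ has radius $1$. An element of $\fj(D)$ is a rapid operator $x:\ell^2\to A^2(U)\otimes\ell^2$, with $U$ an open polydisc of radius greater than $1$. Its Taylor coefficients are $x_\alpha=(c_\alpha\otimes1)x$, for functionals $c_\alpha$ on $A^2(U)$ whose norms decay geometrically in $|\alpha|$. So $\sum_\alpha\|x_\alpha\|_p^p<\infty$ for all $p$, and $x\in\fa_0(D)$.

Now let $x=\sum x_\alpha z^\alpha\in\fa_0(D)$, and let $U\supset D'$ be an open polydisc of radius $r<1$. We must show that $x:\ell^2\to A^2(U)\otimes\ell^2$ is rapid. Let $x_N=\sum_\zeta l_\zeta\otimes x(\zeta)$ be the Lagrange interpolation of $x$ at the $N^d$ points $\zeta$ with $\zeta_i^N=r^N$. Here $l_\zeta(z)=\prod_i\frac1N\sum_{0\leq j<N}(z_i/\zeta_i)^j$ is bounded by $1$ on $U$. So for $p\leq1$ the operator $x_N$ satisfies $\|x_N\|_p^p=O(N^d)$. Interpolation fixes $z^\alpha$ if all $\alpha_i<N$, and otherwise sends it to a monomial bounded by $r^{|\alpha|}$ on $U$. As the $x_\alpha$ are bounded, $\|x-x_N\|=O(r^N)$. Therefore
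$$s_n(x)=O\big((N^d/n)^{1/p}\big)+O(r^N).$$
Taking $N=\lceil n^{1/2d}\rceil$ gives $s_n(x)=O(n^{-1/2p})$ for every $p\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:germ}]
We have $\OO_0=\colim_D\OO(D)$. Both $K$ and $\THH$ preserve the corresponding colimit of module categories. By Corollary \ref{cor:hkr}, all the values of $\THH$ involved are $d$-truncated, and homotopy fixed points for $S^1$ preserve filtered colimits of $d$-truncated spectra. So $\Kinf$ preserves this colimit as well. By Lemma \ref{lm:ideal} and (1),
$$\Kinf(\Mod_{\OO(D)}(\Nuc))\simeq F(J_{\OO(D)})\simeq\Kinf(\Nuc)\oplus F(\fj(D)).$$
It is thus enough to show that $F_n(\fj(D_1))\to F_n(\fj(D_4))$ is zero for polydiscs $D_1,\dots,D_4$ of strictly decreasing positive radii. By Lemma \ref{lm:sandwich}, this map factors through $F_n(\fa_0(D_1))\to F_n(\fa_0(D_3))$. By Proposition \ref{prop:inj}, the latter is zero if $F_n(\fa_2(D_1))\to F_n(\fa_2(D_3))$ is.

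Let $L(D)$ be the uniform closure on $D$ of the scalar polynomials without constant term. By the Cauchy estimates, restriction factors as
$$\fa_2(D_1)\to L(D_2)\hot\LL^2\to L(D_3)\hot\LL^2\to\fa_2(D_3).$$
The formula $f\mapsto f(tz)$, for $t\in[0,1]$, is a smooth homotopy from $0$ to the restriction $L(D_2)\to L(D_3)$. So the middle map is zero on $F_n$ by (4).
\end{proof}

\section{Analytic $K$-theory}\label{sec:global}
In this section we pass from germs to manifolds, and use the Riemann sphere to finish the computation.

\subsection{Descent}
\begin{defn}
Let $X$ be a complex manifold. Let $\OO_X$ be the commutative algebra in $\Sh(X;\Sp)\otimes\Nuc$ obtained by sheafifying $U\mapsto\OO(\overline U)$ on relatively compact open sets. For a compact subset $Z\subset X$, put
$$\Nuc(Z):=\Mod_{\OO_X|_Z}(\Sh(Z;\Sp)\otimes\Nuc).$$
For a localizing invariant $E$ we write $E(Z)=E(\Nuc(Z))$, and we define $\Kan(X):=\lim_ZK(Z)$.
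\end{defn}

The categories $\Nuc(Z)$ are rigid, and the restriction functors between them, as well as pullbacks along holomorphic maps, are internal left adjoints \cite[Examples 4.38, 4.43 and 4.45, Observation 4.51, Proposition 4.56]{Ram}. The stalks of $\OO_X$ are isomorphic to $\OO_0$. Evaluating $\OO_X$ on $H\in\Hilb$ gives the sheaf of $H^*$-valued holomorphic functions.

By \cite[Theorem 7.3.4.9]{HTT}, a sheaf of spectra on $X$ is the same as a presheaf on compact subsets which vanishes on $\emptyset$, satisfies the Mayer--Vietoris property, and whose value on $Z$ is the colimit of its values on the compact neighborhoods of $Z$.

\begin{prop}\label{prop:sheaves}
For $E\in\{K,\HC^-,\HP,\Kinf\}$, the functor $Z\mapsto E(Z)$ is a sheaf on $X$. We have
$$\HC^-(Z)\simeq\prod_p\RG(Z,\Omega^{\geq p}_X)[2p],\qquad\HP(Z)\simeq\prod_p\RG(Z,\CC)[2p].$$
For $E=\HP$ and $E=\Kinf$, the canonical map $\RG(Z,E(\Nuc))\to E(Z)$ from the cohomology of the constant sheaf is an equivalence.
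\end{prop}
\begin{proof}
The functors $\Nuc(Z\cup Z')\to\Nuc(Z)$ and $\Nuc(Z')\to\Nuc(Z\cap Z')$ are localizations with the same kernel. This gives the Mayer--Vietoris property for all $E$. Moreover $\Nuc(Z)$ is the colimit of the $\Nuc(Z')$ over the compact neighborhoods $Z'$ of $Z$, because the same holds for categories of sheaves. So $K$ and $\THH$ define sheaves.

Consider the $S^1$-equivariant maps
$$\THH(Z)\leftarrow\THH(\Mod_{\OO(Z)}(\Nuc))\to\Big(\bigoplus_n\Omega^n(Z)[n],\ d\Big).$$
They are equivalences on stalks by Corollary \ref{cor:hkr}. Sheafifying identifies $\THH(Z)$ with $\RG(Z,\bigoplus_n\Omega^n_X[n])$, with circle action given by $d$. Taking fixed points and Tate constructions, and using the holomorphic Poincar\'e lemma, gives the two formulas. Only finitely many factors contribute in each degree, uniformly in $Z$. So $\HC^-$ and $\HP$ define sheaves, the latter is constant, and $\Kinf$ defines a sheaf as well. The last claim for $\Kinf$ can now be checked on stalks, where it is Theorem \ref{thm:germ}.
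\end{proof}

\subsection{Periodicity}
\begin{lm}\label{lm:P1}
For every localizing invariant $E$, the line bundles $\OO$ and $\OO(-1)$ induce an equivalence $E(\Nuc)^{\oplus2}\simeq E(\PP^1)$.
\end{lm}
\begin{proof}
We follow Beilinson's argument. Let $q_*:\Nuc(\PP^1)\to\Nuc$ be the global sections functor. We have $q_*\OO=\one$ and $q_*\OO(-1)=0$. After evaluation on $H\in\Hilb$, this is the usual computation with the Cauchy integral and Laurent series, for $H^*$-valued functions. On $\PP^1\times\PP^1$, the sequence
$$\OO(-1)\boxtimes\OO(-1)\to\OO\boxtimes\OO\to\Delta_*\OO$$
is a cofiber sequence. On stalks, the first map is invertible off the diagonal, and on the diagonal we get the split exact sequence from the proof of Corollary \ref{cor:hkr}. Hence every $M\in\Nuc(\PP^1)$ is the cofiber of a map $q_*(M(-1))\otimes\OO(-1)\to q_*M\otimes\OO$. So $\OO(-1)$ and $\OO$ give a semiorthogonal decomposition of $\Nuc(\PP^1)$ into two copies of $\Nuc$, whose inclusions are internal left adjoints.
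\end{proof}

\begin{cons}\label{cons:b}
Write $k=K(\Nuc)$, a commutative ring spectrum. By Lemma \ref{lm:P1}, $K(\PP^1)$ is the free $k$-module on $1$ and $h=1-[\OO(-1)]$. The $k$-linear map $\RG(S^2,k)\to K(\PP^1)$ is compatible with pullback to a base point. On the fibers of these pullbacks it gives a map $\Sigma^{-2}k\to k\cdot h$, which is multiplication by an element
$$b\in K_{-2}(\Nuc).$$
\end{cons}

By Theorem \ref{thmA}, $\pi_*\HC^-(\Nuc)=\CC[t]$ with $t$ in degree $-2$. For dualizable $\Nuc$-modules, we therefore have $\HP=\HC^-[t^{-1}]$.

\begin{prop}\label{prop:periodic}
The element $b$ acts invertibly on $\Kinf(\Nuc)$, and its image in $\HC^-_{-2}(\Nuc)$ is $ct$ for some $c\in\CC^\times$.
\end{prop}
\begin{proof}
Let $E$ be $\Kinf$ or $\HP$. Both are modules over $K$, and Lemma \ref{lm:P1} gives $E(\PP^1)\simeq K(\PP^1)\otimes_kE(\Nuc)$. So the map $\RG(S^2,E(\Nuc))\to E(\PP^1)$ is obtained from that of Construction \ref{cons:b} by tensoring with $E(\Nuc)$ over $k$. It is an equivalence by Proposition \ref{prop:sheaves}. Thus $b$ acts invertibly on $E(\Nuc)$. For $E=\HP$ this says that $c\neq0$.
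\end{proof}

To start the periodicity we need two groups, whose values are classical.

\begin{lm}\label{lm:low}
We have $K_{-1}(\Nuc)=0$ and $K_0(\Nuc)=\ZZ\cdot[\one]$.
\end{lm}
\begin{proof}
By Lemma \ref{lm:ideal}, $k=\fib(K(B)\to K(B/J))$, and $K(B)=0$ by the Eilenberg swindle. Suppose $x\in B$ and $x^2-x\in J$. The spectrum of $x$ can only accumulate at $0$ and $1$. So there is a locally constant function $f$ near it, with values in $\{0,1\}$, such that $f(\lambda)-\lambda$ is divisible by $\lambda^2-\lambda$. Then $f(x)$ is an idempotent congruent to $x$ modulo $J$. The same applies to matrices, so $K_0(B)\to K_0(B/J)$ is onto and $K_{-1}(\Nuc)=0$.

By excision in degree $0$, $K_0(\Nuc)=K_0(J)$. The ideal $J$ is dense in the algebra of compact operators, and it is closed under holomorphic functional calculus, as are its matrix algebras. So both have the same $K_0$. This is $\ZZ$, generated by a projection of rank one, which corresponds to $\one$.
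\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Proposition \ref{prop:periodic}, $k/b\simeq\HC^-(\Nuc)/t\simeq\CC$. So $b:\pi_{n+2}k\to\pi_nk$ is an isomorphism for $n\neq0,-1$, and there is an exact sequence
$$0\to\pi_2k\xrightarrow{b}\pi_0k\to\CC\to\pi_1k\xrightarrow{b}\pi_{-1}k\to0.$$
By Lemma \ref{lm:low}, $\pi_{-1}k=0$ and $\pi_0k\to\CC$ is the inclusion of $\ZZ$. Hence $\pi_2k=0$ and $\pi_1k=\CC/\ZZ$, and the remaining groups follow.
\end{proof}

\subsection{Deligne cohomology}
\begin{proof}[Proof of Theorem \ref{thmC}]
Let $Z\subset X$ be compact. By Propositions \ref{prop:sheaves} and \ref{prop:periodic}, $b$ acts invertibly on $\Kinf(Z)$, and $\HC^-(Z)[b^{-1}]=\HP(Z)$. So we have a pullback square of sheaves
\[\begin{tikzcd}
K(Z)\arrow[r]\arrow[d] & \HC^-(Z)\arrow[d]\\
K(Z)[b^{-1}]\arrow[r] & \HP(Z)
\end{tikzcd}\]
whose horizontal fibers are $\Kinf(Z)$. Put $L=k[b^{-1}]$. Since the sheaves $\Kinf$ and $\HP$ are constant, the map $\RG(Z,L)\to K(Z)[b^{-1}]$ is an equivalence, and the bottom arrow is induced by $L\to\HP(\Nuc)$. All of this is natural for holomorphic maps. It remains to identify $L$ and this map.

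By the proof of Theorem \ref{thmB}, $\pi_*L=\ZZ[b^{\pm1}]$. The classes $[\OO(-1)]\in K_0(\PP^n)$ define a class $\lambda\in\lim_nL^0(\mathbb{CP}^n)=L^0(\mathbb{CP}^\infty)$. The Segre embeddings show that $\lambda:\Sigma^\infty_+\mathbb{CP}^\infty\to L$ is a map of homotopy ring spectra. By Construction \ref{cons:b}, the restriction $h$ of $1-\lambda$ to $\mathbb{CP}^1$ corresponds to the unit $b^{-1}\in\pi_2L$. Snaith's theorem \cite{Sna} says that inverting the Bott class in $\Sigma^\infty_+\mathbb{CP}^\infty$ gives $\KU$. So $\lambda$ extends to a map $\KU\to L$ which, for a suitable choice of the sign of the Bott class $\beta$, sends $\beta^p$ to $b^{-p}$ for all $p$. It is an equivalence.

The composite $\KU\to L\to\HP(\Nuc)$ sends $\beta^p$ to $c^{-p}t^{-p}$. A map to a rational spectrum is determined by its effect on homotopy groups. So this composite is the Chern character, once we rescale the $p$-th factor of both $\HC^-$ and $\HP$ by $c^p$. Proposition \ref{prop:sheaves} identifies the right column, and we take the limit over $Z$.
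\end{proof}

\begin{cor}\label{cor:hodge}
Let $X$ be a compact complex manifold. For all $n\in\ZZ$,
$$\Kan_n(X)\otimes\QQ\cong\bigoplus_{p\in\ZZ}H^{2p-n}_{\mathcal D}(X,\QQ(p)).$$
If $X$ is K\"ahler, the image of $\Kan_0(X)\to\KU^0(X)$ consists of the classes $\xi$ such that $\mathrm{ch}_p(\xi)$ has type $(p,p)$ for all $p$. In particular, the Chern character maps $\Kan_0(X)\otimes\QQ$ onto the space of rational Hodge classes.
\end{cor}
\begin{proof}
Rationalize the square of Theorem \ref{thmC}. The Chern character splits $\KU\otimes\QQ$ as $\bigoplus_p\QQ[2p]$, and $\QQ\times_{\Omega^\bullet}\Omega^{\geq p}$ is the Deligne complex, up to the factor $(2\pi i)^p$. This gives the first claim. By the Mayer--Vietoris sequence of the integral square, $\xi$ lifts if and only if $\mathrm{ch}_p(\xi)\in F^pH^{2p}(X,\CC)$ for all $p$. For a rational class on a compact K\"ahler manifold, this means that it has type $(p,p)$.
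\end{proof}

We end with a question that our method leaves open. Proposition \ref{prop:inj} uses that $J$ is the intersection of a sequence of ideals which starts at a Schatten ideal and has nilpotent successive quotients. We have no substitute for this when $J$ is replaced by a smaller ideal.

\begin{ques}\label{ques:gas}
Does Theorem \ref{thmC} hold if $J$ is replaced by the ideal of operators whose singular values are $O(\exp(-n^\delta))$ for some $\delta>0$?
\end{ques}

\end{document}
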